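\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\bA}{\mathbf A}
\newcommand{\fs}{\mathfrak s}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Or}{\mathrm{O}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\inv}{inv}
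\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}

\title[The growth of the cohomology of $\cA_g$ and $\SL_n(\ZZ)$]{The growth of the cohomology of $\cA_g$ and $\SL_n(\ZZ)$, degree by degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brown, Chan, Galatius, and Payne gave exponential lower bounds for $\dim H^{2g+k}_c(\cA_g)$, for almost every fixed $k$. We find the true order of growth, uniformly in $k$. Up to the middle degree, and for $k\neq 1,3$, the dimension is $\rho^g\big(k!+\binom{g}{\lfloor k/5\rfloor}\big)e^{O(k+\log g)}$, where $\rho$ is the real root of $\rho^3=\rho+1$. For fixed $k$ it is a polynomial multiple of $\rho^g$, up to a subexponential error. Above the middle degree we determine its logarithm up to $O(g^2)$. For weight zero cohomology and for $\SL_g(\ZZ)$ we obtain the same estimate when $41\le k\le g^{1/6}$. For larger $k$, our lower bound in those two cases has $\sqrt{k!}$ in place of $k!$.
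\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we determine how fast the individual Betti numbers of $\cA_g$ grow with $g$, where $\cA_g$ is the moduli space of principally polarized complex abelian varieties of dimension $g$. We write
\[
b(g,k)=\dim H^{2g+k}_c(\cA_g;\QQ),\qquad b_0(g,k)=\dim W_0H^{2g+k}_c(\cA_g;\QQ).
\]
Implied constants are absolute unless a subscript says otherwise, and $C$ is an absolute constant that may change from one occurrence to the next.

Brown, Chan, Galatius, and Payne made $\bigoplus_g W_0H^*_c(\cA_g)$ into a Hopf algebra. They deduced that $b_0(g,k)$, and hence $b(g,k)$, is bounded below by an exponential function of $g$ when $k=0$ or $k\ge 41$, and for some values in between \cite[Corollary~1.5 and \S7.3]{BCGP}. We prove matching upper and lower bounds, and we allow $k$ to vary with $g$.

\subsection{Growth up to the middle degree}
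Let $\rho=1.3247\ldots$ be the real root of $\rho^3=\rho+1$.

\begin{theorem}\label{thm:main}
For all sufficiently large $g$, and all $k\ne1,3$ with $0\le k\le g^2/2$,
\[
\dim H^{2g+k}_c(\cA_g;\QQ)=\rho^g\left(k!+\binom{g}{\lfloor k/5\rfloor}\right)e^{O(k+\log g)}.
\]
The upper bound holds for every $k\ge0$.
\end{theorem}

\noindent The middle degree corresponds to $k=(g^2-3g)/2$, and the groups with $k<0$ vanish \cite{Deng2}. The binomial term counts words in the canonical classes of \cite{BCGP}. The factorial term comes from automorphic forms of genus about $\sqrt{2k}$, and it takes over near $k=g^{1/6}$. By Poincar\'e duality, the theorem also describes $H^{g^2-g-k}(\Sp_{2g}(\ZZ);\QQ)$.

\begin{corollary}\label{cor:log}
Uniformly in the range of Theorem~\ref{thm:main}, we have $\log b(g,k)\sim g\log\rho+\log k!$ as $g\to\infty$.
\end{corollary}

For fixed $k$ there is an asymptotic formula.

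\begin{theorem}\label{thm:fixed}
For each $k\ge0$ there is a polynomial $p_k$ such that
\[
b(g,k)=p_k(g)\rho^g+O_{k,\varepsilon}(e^{\varepsilon g})\qquad\text{for every }\varepsilon>0.
\]
If $k\ne1,3$, then $p_k$ is nonzero, of degree $k/5+O(1)$. The same holds for $b_0(g,k)$, with the condition $k\neq 1,3$ replaced by the condition that $k=0$ or $k\ge41$.
\end{theorem}

\subsection{Growth above the middle degree}
Beyond the middle degree the Betti numbers fall off according to a different law.

\begin{theorem}\label{thm:above}
Write $k=(g^2+z^2)/2$, with $0\le z\le g$. Then
\[
\log\big(1+b(g,k)\big)=(g-z)^2\log g+O(g^2).
\]
\end{theorem}

\noindent Thus, if $i/g^2\to x\in(0,1)$, then $\log\dim H^i_c(\cA_g)/(g^2\log g)$ tends to $2x$ for $x\le\frac12$, and to $(1-\sqrt{2x-1})^2$ for $x\ge\frac12$.

\subsection{Weight zero cohomology and the unstable cohomology of \texorpdfstring{$\SL_n(\ZZ)$}{SLn(Z)}}
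The next result sharpens \cite[Corollaries~1.5 and~1.9]{BCGP}.

\begin{theorem}\label{thm:SL}
Let $\beta$ be either $b_0(g,k)$ or $\dim H^{\binom g2-g-k}(\SL_g(\ZZ);\QQ)$. For large $g$ and $41\le k\le\frac14g^2(1-C/\log g)$,
\[
\rho^g\left(\sqrt{k!}+\binom{g}{\lfloor k/5\rfloor}\right)e^{-C(k+\log g)}\ \le\ \beta\ \le\ \rho^g\left(k!+\binom{g}{\lfloor k/5\rfloor}\right)e^{C(k+\log g)}.
\]
The upper bound holds for every $k\ge0$.
\end{theorem}

\noindent The two bounds agree up to $e^{O(k+\log g)}$ when $k\le g^{1/6}$. They give $\log\beta\sim g\log\rho$ whenever $k=o(g/\log g)$, and they determine $\log\beta$ within a factor $2+o(1)$ throughout the stated range.

\subsection{Relation to earlier work}
Brown, Panzer, and Portner \cite{BPP} proved that all the classes $\omega^{4j+1}$ generate a free Lie algebra, which gives a lower bound of order $\rho^g$ for $b_0(g,0)$. Pal and Payne \cite{PP} proved that $\bigoplus_g H^*_c(\cA_g)$ is a free module over its weight zero part, and extended the exponential lower bound for $b(g,k)$ to every fixed $k\ne1,3$. Deng \cite{Deng1,Deng2} proved the Church--Farb--Putman vanishing conjecture and its symplectic analog. At the other end of our range, the order of magnitude $g^{g^2}$ is that of the orbifold Euler characteristic \cite{Harder}. Cuspidal classes for $\GL_n(\ZZ)$ were first constructed in \cite{BCG}, and their number is bounded below in \cite{Count}. We know of no earlier upper bound that matches the exponential lower bounds, and of no estimate that is uniform in $k$.

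Our framework, like Deng's, is Franke's description of cohomology by automorphic forms \cite{Franke98,Franke08}. Several ingredients of Sections~\ref{sec:prelim} and~\ref{sec:clusters} have counterparts in \cite{Deng1,Deng2}: the degree formula, the bar complex for the trivial Hecke eigenvalues, the use of constant terms to group and cut inducing data, and the use of the classification of Chenevier and Lannes \cite{CL}. To count classes we need more than vanishing. We need a bound for the number of cusp forms with explicit dependence on the rank (Section~\ref{sec:count}). We also need to know that each cusp form raises the degree by enough to offset that number (Section~\ref{sec:clusters}). The factorial lower bounds come from even unimodular lattices (Section~\ref{sec:lattices}).

\begin{remark}
The results on $b(g,k)$, and the term $\sqrt{k!}$ in Theorem~\ref{thm:SL}, use Arthur's endoscopic classification \cite{Arthur}. See \cite{CPT} for the dependence of that work on the general weighted fundamental lemma. Our other statements about $b_0(g,k)$ and $\SL_n(\ZZ)$ do not use it.
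\end{remark}

\subsection{Further questions}
Our results leave three gaps. For $k=1,3$ we have only an upper bound. The same is true in the highest degrees, where $g-z=O(g/\sqrt{\log g})$ in Theorem~\ref{thm:above}. Finally, we do not know which side of Theorem~\ref{thm:SL} is correct for large $k$. The lower bound uses only self-dual cusp forms, while the upper bound must allow for all of them.

\begin{question}
Does the upper bound in Theorem~\ref{thm:SL} hold with $\sqrt{k!}$ in place of $k!$\,?
\end{question}

\section{Preliminaries}\label{sec:prelim}

Let $G$ be either $\Sp_{2g}$, with $K=\mathrm U(g)$, or $\GL_n$, with $K=\SO(n)$. All automorphic forms have level one. Let $\bA(G)$ be the space of automorphic forms whose generalized infinitesimal character is that of the trivial representation. By \cite[Theorem~18]{Franke98}, its $(\mathfrak g,K)$-cohomology is the complex cohomology of $\cA_g$ or of $P_n/\SL_n(\ZZ)$, where $P_n$ is the cone of positive definite forms. For a module with some other regular integral infinitesimal character, ``cohomology'' means relative Lie algebra cohomology with the matching finite-dimensional coefficients.

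A class of degree $q$ has \emph{codegree} $i=\dim G(\RR)/K-q$. Its \emph{excess} is $i-2g$ or $i-2n$. By Poincar\'e duality, $b(g,k)$ is the dimension of the cohomology of $\bA(\Sp_{2g})$ in excess $k$. In generating series, a class of excess $k$ is counted by $s^gt^k$ or $s^nt^k$. We will use the identity
\begin{equation}\label{eq:inflation}
\dim H_c^{2n+k}(P_n/\GL_n(\ZZ))=b_0(n,k)+b_0(n-1,k+1)
\end{equation}
from \cite[\S2.1]{BCGP}.

\subsection{Atoms, blocks, and data}
The \emph{weights} of a representation are the eigenvalues of its infinitesimal character in the standard representation of the dual group. The set $\Sigma$ of weights of $\bA(\Sp_{2g})$ is the interval of integers $[-g,g]$. For $\GL_n$ we twist by a power of $|\det|$, so that $\Sigma$ is any interval of $n$ integers.

An \emph{atom} of \emph{size} $m$ and \emph{center} $c\in\RR$ is a representation $A=\pi|\det|^c$ whose weights are $m$ distinct integers, where $\pi$ is cuspidal on $\mathrm{PGL}_m$. We also write $A$ for its set of weights, and $m_A,c_A$ for its size and center. By Clozel's purity lemma \cite[Lemme~4.9]{Clozel}, this set is symmetric about $c$. Moreover, $A_\infty$ is induced from the discrete series of $\GL_2(\RR)$ attached to the symmetric pairs of weights, together with a character if $m$ is odd. An atom is a \emph{point} if $m=1$, and is \emph{large} otherwise.

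For $y\notin A$, let $\nu_A(y)$ be the smaller of the numbers of elements of $A$ below and above $y$. For disjoint atoms $A$ and $B$, put
\[
\lambda(A)=\sum_{y\in\ZZ\setminus A}\nu_A(y),\qquad \nu_A(B)=\sum_{y\in B}\nu_A(y),\qquad \iota(A,B)=\max\{\nu_A(B),\nu_B(A)\}.
\]
There are at least $\iota(A,B)$ pairs $(a,b)\in A\times B$ with $a<b$, and at least $\iota(A,B)$ with $a>b$.

An atom of size $2$ comes from an elliptic cusp form of weight $\lambda(A)+2$. The atoms with $\max A-\min A\le22$ are listed in \cite[Theorem~F]{CL}. Those of size at least $3$ have either $m=3$ and $\lambda=20$, or $m=4$ and $\lambda\ge22$. Since always $\lambda(A)\ge\max A-\min A+1-m$, we get
\begin{equation}\label{eq:CL}
\lambda\in\{10,14,16,18,\ldots\}\ \text{ if }m=2,\qquad \lambda\ge20\ \text{ if }m=3,\qquad \lambda\ge24-m\ \text{ if }m\ge4.
\end{equation}

A \emph{block} of center $c$ is a Speh representation $\pi[d]|\det|^c$ of $\GL_{md}$, built from pairwise disjoint atoms $\pi|\det|^{c+j}$, where $j=\frac{1-d}2,\ldots,\frac{d-1}2$. By \cite{MW89}, the blocks are the discrete automorphic representations of general linear groups that have distinct integer weights. The cohomology of a block, tensored with $\CC[\log|\det|]$, is known \cite{Speh,VZ}. It has dimension at most $2^{md}$, and its codegrees satisfy
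\begin{equation}\label{eq:speh}
1+d\Big\lfloor\frac{m^2}4\Big\rfloor+\binom d2\binom m2\ \le\ i\ \le\ \frac12\binom{md+1}2+\theta(m,d).
\end{equation}
Here $\theta(m,d)$ is $md^2/4$ for even $m$, and $(md^2+d)/4$ for odd $m$. For even $m$, both characters of $\Or(md)/\SO(md)$ occur at the upper end of \eqref{eq:speh}. For $m=1$ the cohomology is that of $\SU(d)/\SO(d)$, an exterior algebra on generators of distinct positive degrees.

For symplectic groups we use the following form of Arthur's classification. See \cite[Theorem~1.5.2]{Arthur}, \cite[Theorems~4.7.2 and~7.1.3]{TaibiEC}, and \cite[\S2]{CPT}.

\begin{theorem}[Arthur, Ta\"ibi]\label{thm:arthur}
Let $S_0=-S_0$ be a set of $2h+1$ integers. The discrete spectrum of $\Sp_{2h}$ with weights $S_0$ is a direct sum of modules $\sigma_\psi$. Here $\psi=\{\pi_i[d_i]\}$ runs over the sets of blocks of center $0$ that partition $S_0$, with $\pi_i$ orthogonal for odd $d_i$ and symplectic for even $d_i$. The Satake parameters of $\sigma_\psi$ are those of the atoms of $\psi$.

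List the numbers $d_i-1,d_i-3,\ldots,1-d_i$, each repeated $m_i$ times, as $0,\pm e_1,\ldots,\pm e_h$, with $e_j\ge0$. Then the cohomology of $\sigma_\psi$ is nonzero, and its Poincar\'e polynomial, by degree or by codegree, is coefficientwise at most
\[
t^{q(\psi)}\prod_{j=1}^h(1+t^{e_j}),\qquad q(\psi)=\binom{h+1}2-\sum_i\frac{m_i}2\Big\lfloor\frac{d_i^2}4\Big\rfloor .
\]
\end{theorem}

A \emph{datum} $x$ for $\GL_n$ is a set of blocks that partition $\Sigma$; we call these its \emph{parts}. A datum for $\Sp_{2g}$ consists of blocks $S_1,\ldots,S_p$ of positive center and a parameter $\psi$ with weights $S_0$, such that the \emph{parts} $S_0,\pm S_1,\ldots,\pm S_p$ partition $\Sigma$. Here $-S_j$ denotes the dual of $S_j$. The \emph{spectrum} of $x$ is the set of atoms of all its parts. Let $\gamma_x\colon\Sigma\to\RR$ send a weight to the center of the part containing it.

A datum is determined by its spectrum and $\gamma_x$. Indeed, two blocks with the same $\pi$ and the same center have lengths $d$ of the same parity, so they cannot be disjoint.

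\subsection{Constant terms}
An ordered partition $Q$ of $\Sigma$ determines a standard parabolic subgroup, together with an infinitesimal character of its Levi subgroup $L_Q$. For $\Sp_{2g}$ we require that negation reverse $Q$; the middle part then belongs to the symplectic factor, and the earlier parts to the general linear factors. Let $\bA(L_Q)$ be the space of automorphic forms with this generalized infinitesimal character. The corresponding component of the constant term is a map to the normalized induction,
\[
\ct_Q\colon\bA(G)\to\Ind_Q\bA(L_Q).
\]

For a datum $x$, let $Q_x$ list its parts by decreasing center, with ties broken in any way. Let $I_x$ be induced from the discrete representations in $x$, tensored with the polynomials in the functions $\log|\det|$ on $L_{Q_x}$. Differentiate the Eisenstein series of $x$ in the spectral parameter, and expand them along a generic line through the parameter of $x$. Let $E_x$ be the span of all the Laurent coefficients. The constant coefficients define a linear map $I_x\to E_x$, whose image we call $N_x$. Franke's theorem \cite[Theorem~14]{Franke98} gives
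\[
\bA(G)=\bigoplus_xN_x\qquad\text{as vector spaces.}
\]
The colimits in his statement reduce to single terms, because the infinitesimal character is regular. By strong multiplicity one \cite{JS81}, the sum $\bA_\fs$ of the $N_x$ with spectrum $\fs$ is a generalized Hecke eigenspace. Hence $\bA(G)=\bigoplus_\fs\bA_\fs$ as modules.

The constant term of an Eisenstein series is a sum over double cosets in the Weyl group; see \cite[II.1.7]{MW95} and \cite[\S6]{BL}. By regularity, only one double coset can contribute to $\ct_Q$. Its term is built from that constant term of the inducing form in which each part of $x$ is divided and ordered according to $Q$. In particular, $\ct_{Q_x}$ is left inverse to $I_x\to N_x$. If the parts of $x$ refine $Q$, the term is an Eisenstein series on $L_Q$ composed with an intertwining operator $M_{x,Q}$, which reorders the parts of $x$ first by $Q$ and then by center.

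\begin{lemma}\label{lem:exponents}
Suppose that $\ct_Q(E_x)\ne0$. Let $S$ be a part of $x$, and let $\gamma\colon S\to\RR$ be constant on the parts of $Q$ and weakly decreasing along them. Then $\sum_{y\in S}\gamma(y)(y-\gamma_x(y))\le0$.
\end{lemma}

\begin{proof}
The sum vanishes for constant $\gamma$. For the indicator function of an initial union of parts, the inequality is Langlands' criterion for square-integrability \cite[I.4.11]{MW95}, applied to the inducing form. Every $\gamma$ is a constant plus a nonnegative combination of such functions.
\end{proof}

Let $x$ and $x'$ have spectrum $\fs$, and suppose that $\ct_{Q_x}(E_{x'})\ne0$. Summing the lemma over the parts of $x'$ gives
\begin{equation}\label{eq:height}
\|\gamma_x\|^2=\sum_y\gamma_x(y)\,y\le\langle\gamma_x,\gamma_{x'}\rangle .
\end{equation}
So either $x'=x$ or $\|\gamma_{x'}\|>\|\gamma_x\|$. Order the data by increasing $\|\gamma_x\|$. The sum of the $N_x$ over an initial segment is then the joint kernel of the maps $\ct_{Q_x}$ for the later data. Thus $\bA_\fs$ has a filtration by submodules with subquotients $I_x$, in this order. The same applies to Levi subgroups.

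\begin{lemma}\label{lem:group}
Let $\cX$ be a set of data of spectrum $\fs$ that refine $Q$. View them also as data for $L_Q$, with associated spaces $N_x^Q\subset E_x^Q$. Suppose that $T=\bigoplus_{x\in\cX}N_x^Q$ is a submodule containing each $E^Q_x$, and that each $M_{x,Q}$ is holomorphic and invertible at the parameter of $x$. Then $\ct_Q$ maps $\bigoplus_{x\in\cX}N_x$ bijectively onto $\Ind_QT$.
\end{lemma}

\begin{proof}
Filter $T$ as above, and induce. The space $\ct_Q(N_x)$ has values in $E^Q_x$, so it lies in the step indexed by $x$. Its map to the corresponding subquotient is the map that $M_{x,Q}$ induces on $I_x$. This map is bijective.
\end{proof}

\subsection{Degrees}\label{sec:degrees}
Let $T$ be a submodule of $\bA(L_Q)$, and let $\mathfrak n$ be the nilradical. By Kostant's theorem and \cite[III.3]{BW}, the cohomology of $\Ind_QT$ is the cohomology of $T$ with coefficients in one summand of $H^*(\mathfrak n)$, taken invariant under $\pi_0(K\cap L_Q)$. The codegree goes up by the number $\ell(Q)$ of roots in $\mathfrak n$ whose coroots are negative on the infinitesimal character of $T$.

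Let $\inv(Q)$ be the number of pairs $y<y'$ in $\Sigma$ with $y$ in an earlier part than $y'$. For $\GL_n$ we have $\ell(Q)=\inv(Q)$. For $\Sp_{2g}$, each coroot corresponds to two pairs exchanged by negation, and the pairs $\{y,-y\}$ are left over. Thus
\begin{equation}\label{eq:ell}
2\ell(Q)=\inv(Q)-\#\{\text{negative weights in the parts before the middle one}\}.
\end{equation}

For $Q=Q_x$, the longest Weyl element of $L_Q$ permutes the roots in $\mathfrak n$. Since the centers decrease, a coroot and its image cannot both be negative on the infinitesimal character. Hence $\ell(Q_x)\le\frac12\dim\mathfrak n$. By \eqref{eq:speh} and Theorem~\ref{thm:arthur}, the codegrees of $I_x$ therefore satisfy
\begin{equation}\label{eq:top}
i\le\frac12\binom{n+1}2+\sum\theta(m,d)\ \ \text{ for }\GL_n,\qquad i\le\binom{g+1}2+\frac12\sum\theta(m,d)\ \ \text{ for }\Sp_{2g}.
\end{equation}
The sums run over all blocks, including the $-S_j$ and the blocks of $\psi$.

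\subsection{The trivial spectrum}
The spectrum consisting only of points is called \emph{trivial}. For $\GL_n$, the signs $+$ and $-$ will refer to the summands dual to the compactly supported cohomology of $P_n/\GL_n(\ZZ)$ with constant and determinant coefficients, respectively. Put $\xi^+=s/t$, $\xi^-=s^2/t$, and
\[
V^+=\sum_{j\ge1}s^{2j+1}\prod_{l=1}^{j-1}(1+t^{4l+1}),\quad
V^-=\sum_{j\ge1}s^{2j+2}t^{2j}\prod_{l=1}^{j-1}(1+t^{4l+1}),\quad
\Lambda=\sum_{r\ge0}s^r\prod_{l=1}^{r-1}(1+t^{2l}).
\]
The series $V^+$ counts the canonical classes $\Omega^*_c[-1]$ of \cite{BCGP}.

\begin{proposition}[Franke]\label{prop:trivial}
The generating series for the trivial spectrum is $U^\pm=(1+\xi^\pm)/(1-V^\pm)$ for the groups $\GL_n$, and $\Lambda/(1-V^+)$ for the groups $\Sp_{2g}$.
\end{proposition}

\begin{proof}
Franke \cite{Franke08} identifies this summand of compactly supported cohomology with the cohomology of the diagram of compact duals of the standard Levi subgroups. Invariant forms are closed and restrict to invariant forms, so each compact dual may be replaced by its cohomology. The dual of the resulting complex is a bar complex, as spelled out in \cite[\S2.2]{Deng2}. It computes $\Tor^{B^\pm}(\CC,\CC)$, respectively $\Tor^{B^+}(\CC,M)$. Here $B^\pm=\bigoplus_nH_*(\SU(n)/\SO(n))^\pm$, and $M$ is the sum of the homologies of the Lagrangian Grassmannians.

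Let $x_j$ have degree $4j+1$. Then $B^+$ is the subalgebra of $\bigwedge(x_1,x_2,\ldots)[\sigma]$ spanned by the powers of $\sigma$ and the monomials $x_I\sigma^n$ with $n\ge2\max I+1$. The algebra $B^-$ is the span of those with $n$ even, regraded so that $\sigma^2$ has degree $2$; this element is dual to the Euler class.

Let $\sigma'$ be $\sigma$ or $\sigma^2$, according to the sign. In both cases $B$ is free over $\CC[\sigma']$, and the augmentation ideal of $\overline B=B/\sigma'$ has square zero. Hence $\Tor^B(\CC,\CC[\sigma'])=\Tor^{\overline B}(\CC,\CC)$ has series $1/(1-V^\pm)$. The central element $\sigma'$ acts by zero on this space, so passing from $\CC[\sigma']$ to $\CC$ multiplies the series by $1+\xi^\pm$.

Finally, $M$ is free over $\CC[\sigma]$. The quotient $M/\sigma M$ is dual to the sum of the ideals generated by the top Chern classes, so it has series $\Lambda$. The algebra $\overline B$ acts on it through the augmentation, since the Chern classes vanish on $\SU(n)/\SO(n)$.
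\end{proof}

\section{Counting cusp forms uniformly in the rank}\label{sec:count}

For a fixed group, bounds of the following kind are standard. What matters here is the exponent of $n$.

\begin{proposition}\label{prop:mult}
Let $H$ be $\SL_n(\RR)$, or $\Sp_n(\RR)$ with $n$ even, and let $\Gamma=H\cap\GL_n(\ZZ)$ and $K=H\cap\Or(n)$. Let $F$ be an irreducible summand of $(\CC^n\oplus(\CC^n)^\vee)^{\otimes l}$. If $\Pi$ is irreducible and unitary, and $H^*(\mathfrak h,K;\Pi\otimes F)\ne0$, then the multiplicity of $\Pi$ in $L^2_{\mathrm{cusp}}(\Gamma\backslash H)$ is at most
\[
n^{(\dim H)/2}\,e^{O(n^2+l)}.
\]
\end{proposition}

\begin{proof}
Write $\|\cdot\|$ for operator norms, and put $B=\{y\in H:\|y\|,\|y^{-1}\|\le2\}$. Give $\mathfrak h=\mathfrak k\oplus\mathfrak p$ the inner product $\operatorname{tr}(XY^T)$. Normalize Haar measure so that it pushes forward to the Riemannian volume of $H/K$.

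\emph{Step 1: a mean value inequality.} Let $W=F\otimes\bigwedge^*\mathfrak h_\CC$, with its natural Hermitian norm. The matrix coefficients of $F$ are polynomials of degree $l$ in the entries of $y$ and $y^{-1}$. So $\dim W$ and $\sup_B\|W(y)\|$ are both $e^{O(n^2+l)}$.

The space $(\Pi\otimes W)^K$ is nonzero and finite-dimensional. Choose in it a unit eigenvector $v$ for the commutative algebra $C_c(K\backslash H/K)$. Its eigenvalues are given by a spherical function $\phi_\chi$. Since $H$ is split, $\chi$ is the infinitesimal character of $v$. By \cite{Kostant}, it is the infinitesimal character of $\Pi$ plus a weight of $W$, so it is real. Harish-Chandra's integral formula shows that $\phi_\chi(y)$ is a convex function of real $\chi$. It is also Weyl invariant, so $\phi_\chi(y)\ge\phi_0(y)\ge2^{-n^2}$ for $y\in B$.

Let $q$ be the multiplicity to be bounded. Orthogonal embeddings of $\Pi$ send $v$ to orthonormal cusp forms $f_1,\ldots,f_q\colon\Gamma\backslash H\to W$. Every $f$ in their span satisfies
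\[
\int_BW(y)f(xy)\,dy=f(x)\int_B\phi_\chi(y)\,dy .
\]
The map $xB\to\Gamma\backslash H$ has fibers of size at most $J(x)=\#(\Gamma\cap xB^2x^{-1})$. By the Cauchy--Schwarz inequality, applied to each coordinate of $W$,
\begin{equation}\label{eq:mean}
\sum_{j=1}^q|f_j(x)|^2\le e^{O(n^2+l)}\,J(x)/\vol(B).
\end{equation}

\emph{Step 2: a bound for $J(x)$.} Give $\ZZ^n$ the Euclidean norm $u\mapsto|x^{-1}u|$, and take operator norms accordingly. Let $0=L_0\subset\cdots\subset L_p=\ZZ^n$ be its Harder--Narasimhan filtration \cite{Grayson}. The quotients are semistable, with slopes $\mu_1<\cdots<\mu_p$, where slope means logarithmic covolume divided by rank. In the symplectic case this filtration is self-dual. So in both cases its stabilizer is a parabolic subgroup $P=MN$ of $H$, which we may take to be standard after translating $x$ by $\Gamma$. Comparing the two covolumes of the image of a homomorphism gives the following fact.
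\begin{itemize}
\item[$(*)$] A nonzero homomorphism from a lattice with all slopes at most $\mu$ to a lattice with all slopes at least $\mu'$ has norm at least $e^{\mu'-\mu}$.
\end{itemize}

Cover $B^2$ by $e^{O(n^2)}$ sets of diameter less than $\frac14$. If two elements counted by $J(x)$ lie in the same set, their quotient $u\in\Gamma$ satisfies $\|u-1\|<1$. By $(*)$, the map $L_i\to\ZZ^n/L_{i-1}$ induced by $u-1$ is zero for each $i$. Thus $u\in N(\ZZ)$.

We count such $u$ one block diagonal at a time. Suppose that $u$ and $u'$ agree in the blocks $(i,j)$ with $j-i<d$. For $j-i=d$, the block $(i,j)$ of $u-u'$ is a homomorphism $L_j/L_{j-1}\to L_i/L_{i-1}$ of norm less than $2$, and it equals the same block of $\log(u'^{-1}u)\in\mathfrak n$. Distinct homomorphisms of this kind are at distance at least $e^{\mu_i-\mu_j}$, by $(*)$. Packing balls, we find that each root of $N$ in block $(i,j)$ contributes a factor of at most $5e^{\mu_j-\mu_i}$. Hence
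\begin{equation}\label{eq:J}
J(x)\le e^{O(n^2)}\delta(x),
\end{equation}
where $\delta(x)$, the product of the numbers $e^{\mu_j-\mu_i}$ over the roots of $N$, is the modulus character of $P$ at $x$.

\emph{Step 3: truncation.} The Casimir eigenvalues of $H$ on $\Pi$ and of $K$ on $W$ are polynomially bounded in $n+l$. So $\int|\nabla f_j|^2\le(n+l)^C$.

Fix a standard maximal parabolic $P'=M'N'$, stabilizing a sublattice $L'$. Consider the set of $x$ for which $L'$ is a step $L_i$ of the filtration and $\mu_{i+1}-\mu_i\ge\tau$. This set is invariant under $N'(\RR)$, and its quotient by $P'(\ZZ)$ embeds in $\Gamma\backslash H$. By cuspidality, $f_j$ has mean zero on each orbit $N'(\ZZ)\backslash N'(\RR)x$.

For $\SL_n$ the orbit is a flat torus with dual lattice $\operatorname{Hom}(L',\ZZ^n/L')$. By $(*)$, its first positive Laplace eigenvalue is at least $e^{2\tau}/C$. For $\Sp_n$ we split $f_j$ into its average over the center of $N'$ and the remainder, and apply the same argument to the abelianization and to the center. Their dual lattices are contained in $\operatorname{Hom}(L',L'^\perp/L')$ and $\frac12\operatorname{Hom}(L',\ZZ^n/L'^\perp)$, so the same bound holds.

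Thus the mass of $|f_j|^2$ on our set is at most $Ce^{-2\tau}(n+l)^C$. There are fewer than $n$ choices of $P'$. So, for a suitable $\tau=O(\log(n+l))$, half of the mass of each $|f_j|^2$ lies in the set $\Omega\subset\Gamma\backslash H$ where all consecutive slopes differ by less than $\tau$. By \eqref{eq:mean} and \eqref{eq:J},
\[
q\le e^{O(n^2+l)}\vol(B)^{-1}\int_\Omega\delta(x)\,dx .
\]

\emph{Step 4: volumes.} Divide $\Omega$ into at most $2^n$ strata according to $P$. In horospherical coordinates for $P$, the measure $\delta(x)\,dx$ is a product measure, up to a factor $e^{O(n^2)}$. The factor $N(\ZZ)\backslash N(\RR)$ has volume $1$. The slopes range over a set of volume $(n\tau)^{O(n)}$. The other factors are locally symmetric spaces for $\SL_m(\ZZ)$ and $\Sp_{2h}(\ZZ)$. By the formulas of Minkowski and Siegel, their volumes are $e^{O(m^2)}\prod_{j\le m}\Gamma(j/2)$ and $e^{O(h^2)}\prod_{j\le h}(j-1)!$. Therefore $\int_\Omega\delta\le n^{(\dim K)/2}e^{O(n^2+l)}$.

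The exponential map $\mathfrak p\to H/K$ does not decrease volume. A standard Gaussian vector in $\mathfrak p$ has operator norm at most $C\sqrt n$ with probability at least $\frac12$, and its density is at most $1$. Rescaling gives $\vol(B)\ge n^{-(\dim\mathfrak p)/2}e^{-O(n^2)}$, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:count}
The number of atoms with a given set of weights $A$ of size $m$ is at most $m^{m^2/2}e^{O(m^2+\lambda(A))}$. It is at most $(2+\lambda(A))^C$ if $m\le6$. The number of orthogonal atoms of center $0$ with weights $A$ is at most $m^{m^2/4}e^{O(m^2+\lambda(A))}$.
\end{corollary}

\begin{proof}
Such an atom is cohomological for a representation $F$ of $\SL_m$. The highest weight of $F$, normalized to have a median entry $0$, has entries whose absolute values add up to $\lambda(A)$. So we may take $l=\lambda(A)$ in Proposition~\ref{prop:mult}, and the first bound follows. The second holds because $\dim H^*(\SL_m(\ZZ);F)=O_m(\dim F)$.

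If $\pi$ is orthogonal, then $\{\pi\}$ or $\{\pi,1\}$ is a parameter $\psi$ for $\Sp_{2h}$, with $h=\lfloor m/2\rfloor$. The module $\sigma_\psi$ has nonzero cohomology. It is cuspidal, since a proper cuspidal support would produce an atom disjoint from its negative. There are $e^{O(h^2)}$ cohomological unitary representations with given coefficients \cite{VZ}. Now apply Proposition~\ref{prop:mult} to $\Sp_{2h}$.
\end{proof}

In a spectrum for $\Sp_{2g}$, the atoms of center $0$ are orthogonal, and the others come in dual pairs. So the number of spectra inducing a given partition of the weights is at most
\begin{equation}\label{eq:spectra}
\prod_{A\text{ large}}m_A^{m_A^2/4}\,e^{O(m_A^2+\lambda(A))}.
\end{equation}

\section{Clusters}\label{sec:clusters}

\subsection{A product formula}
Fix a spectrum. A \emph{run} is a maximal interval of points. The function $\nu=\sum_{A\text{ large}}\nu_A$ is constant on each run. Form the union of the real intervals $[\min A,\max A]$, for $A$ large. The atoms lying in one connected component of this union form a \emph{cluster}. The spectrum is the disjoint union of its clusters and of the runs with $\nu=0$.

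Let $Z^\pm$ be the generating series for the cohomology of all spectra for general linear groups that consist of a single cluster, up to translation. Let $Z_0$ be the corresponding series for symplectic groups.

\begin{proposition}\label{prop:product}
Put $Y^\pm=V^\pm+(1+\xi^\pm)Z^\pm$. Then
\[
\sum b_0(g,k)s^gt^k=\frac1{1-Y^+},\qquad \sum b(g,k)s^gt^k=\frac{\Lambda+(1+\xi^+)Z_0}{1-Y^+},
\]
and the generating series for the spaces $P_n/\SL_n(\ZZ)$, $n\geq 1$, is $\sum_\pm(1+\xi^\pm)/(1-Y^\pm)-2$.
\end{proposition}

\begin{proof}
Given $\fs$, let $Q$ list its clusters and its runs with $\nu=0$ in decreasing order. The large atoms of a block interlace, and those of a parameter $\psi$ have weights of both signs. So every datum $x$ of spectrum $\fs$ refines $Q$, and $M_{x,Q}$ is the identity. By Lemma~\ref{lem:group}, $\bA_\fs$ is induced from the tensor product of the corresponding modules for the factors of $L_Q$.

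Here $\ell(Q)=0$, and the coefficients are the top cohomology of $\mathfrak n$, whose sign character is the ratio of the orientation characters for $G$ and $L_Q$. Hence generating series multiply. All general linear factors carry the same sign, and this sign is $+$ if $G=\Sp_{2g}$.

A spectrum for $\GL_n$ is an alternating sequence of possibly empty runs and clusters. So the general linear groups have series $U^\pm/(1-Z^\pm U^\pm)$. Reading a symplectic spectrum outward from $0$ gives $\big(\Lambda/(1-V^+)+Z_0U^+\big)/(1-Z^+U^+)$. Now use Proposition~\ref{prop:trivial} and \eqref{eq:inflation}.
\end{proof}

\subsection{Cancellation along runs}
It remains to bound $Z^\pm$ and $Z_0$. The filtration by the $I_x$ is too fine for this, because a long interval block has classes of very negative excess. These classes cancel in Proposition~\ref{prop:trivial}. We show that most of this cancellation persists inside a cluster. The obstruction comes from central zeros of $L$-functions.

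Call a large atom $\pi|\det|^c$ \emph{special} if $c\notin\ZZ$ and $L(\frac12,\pi)=0$. Atoms of odd size are not special. Neither are those attached to the cusp forms $\Delta$ and $E_4\Delta$ of weights $12$ and $16$, since these forms are positive on the imaginary axis.

\begin{lemma}\label{lem:swap}
Let $S=\pi[d]|\det|^c$ be a block with $m$ even. Let $[a,b]$ be an interval block lying in the middle gap of every atom of $S$. Suppose that neither $a-\frac12$ nor $b+\frac12$ is the center of a special atom of $S$. Then the intertwining operator exchanging the two blocks is holomorphic and invertible at the given parameter.
\end{lemma}

\begin{proof}
By the functional equation, it suffices to treat one direction. Twist the interval by $|\det|^z$. By the Gindikin--Karpelevich formula, the finite places contribute the scalar
\[
\prod_{A\subset S}\ \prod_{y=a}^b\frac{L(z+y-c_A,\pi^\vee)}{L(z+y+1-c_A,\pi^\vee)}=\prod_{A\subset S}\frac{L(z+a-c_A,\pi^\vee)}{L(z+b+1-c_A,\pi^\vee)},
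\]
where $L$ is the finite $L$-function, which is entire. At $z=0$ each argument $u$ lies in $\frac12\ZZ$. Since $[a,b]$ lies in the middle gap, the gamma factors on both sides of the functional equation are finite at $u$. There are no zeros with real part at least $1$ \cite{JS76}. So $L(u,\pi^\vee)$ can vanish only if $u=\frac12$ and $A$ is special, which we have excluded.

At the real place, the operator is the restriction of a product of operators for $\GL_3(\RR)$. Each exchanges a character of weight $y$ with a discrete series of weights $p<y<q$. The representation induced from these two is irreducible, by Speh's criterion \cite{Moeglin}. If $2y\ne p+q$, the operator in one direction is given by a convergent integral and is nonzero, hence invertible. Its composite with the opposite operator is a nonzero constant times $1/\big((y+z-p)(q-y-z)\big)$. So the opposite operator is holomorphic and invertible too. If $2y=p+q$, the operator is a finite nonzero multiple of a unitary one. The same argument applies to the product in the opposite direction, which inverts our operator up to a nonzero scalar.
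\end{proof}

A \emph{cut} of a datum is a half-integer separating two adjacent points that lie in different parts. Consider first the trivial spectrum on an interval $R$. For a set $E$ of half-integers inside $R$, let $\bA(R)^E$ be the sum of the $N_x$ such that $x$ has no cut in $E$. Let $\ct_e$ be the constant term that divides $R$ at $e$, with the upper part first. By Lemma~\ref{lem:exponents}, applied to the indicator function of $y>e$, this map kills $E_x$ unless $e$ is a cut of $x$. If $e$ is a cut of $x$, then $\ct_{Q_x}$ factors through $\ct_e$. It follows that $\bA(R)^E$ is the joint kernel of the $\ct_e$ for $e\in E$.

\begin{lemma}\label{lem:AE}
The cohomology of $\bA(R)^E$ has dimension at most $4^{|R|}$, and vanishes in excess less than $-1-2|E|$.
\end{lemma}

\begin{proof}
There are at most $2^{|R|}$ subquotients $I_x$, each with cohomology of dimension at most $2^{|R|}$. For $E=\emptyset$ the vanishing follows from Proposition~\ref{prop:trivial}. If $e\notin E$ divides $R$ into $R',R''$ and $E$ into $E',E''$, then Lemma~\ref{lem:group} gives an exact sequence
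\[
0\to\bA(R)^{E\cup\{e\}}\to\bA(R)^E\to\Ind\big(\bA(R')^{E'}\otimes\bA(R'')^{E''}\big)\to0 .
\]
By induction the last term has excess at least $-2-2|E|$, and the connecting map lowers the excess by one.
\end{proof}

Now let $\fs$ consist of a single cluster. Call a run \emph{free} unless $G$ is symplectic and the run contains $0$. Call a half-integer \emph{special} if it is the center of a special atom of $\fs$, and let $j_R$ be the number of special half-integers inside the run $R$. Two data are \emph{equivalent} if they have the same parts outside the free runs, and the same special cuts inside them.

Let $\cX$ be an equivalence class. Its special cuts divide the free runs into \emph{pieces}. Let $Q_\cX$ list the pieces and the remaining parts by decreasing center. Let $T_\cX\subset\bA(L_{Q_\cX})$ be the tensor product of the following modules. A piece $R'$ contributes $\bA(R')^E$, where $E$ is the set of special half-integers inside it. Any other general linear factor contributes its block, tensored with $\CC[\log|\det|]$. The symplectic factor, if present, contributes $\sigma_\psi$.

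\begin{proposition}\label{prop:cancel}
The module $\bA_\fs$ has a finite filtration with subquotients $\Ind_{Q_\cX}T_\cX$, one for each equivalence class $\cX$.
\end{proposition}

\begin{proof}
Write $Q=Q_\cX$. For $x\in\cX$, break the ties in $Q_x$ as in $Q$. We first show that $M_{x,Q}$ is holomorphic and invertible. It is a product of exchanges between an interval block in some piece $R'$ and a block $S$ whose center $c$ lies between $\min R'$ and $\max R'$. The atoms of such a block have even size, and $R'$ lies in their middle gaps. We claim that Lemma~\ref{lem:swap} applies to each exchange that occurs.

Otherwise an end of the interval is the center $e$ of a special atom of $S$. Then $e$ is also an end of $R'$, say $e=\min R'-\frac12$. All of $e,e+1,\ldots,2c-e$ are centers of special atoms of $S$, so none of them is a cut inside $R'$. Hence the lowest block of $x$ in $R'$ either is all of $R'$, or extends beyond $2c-e$. In the first case no exchange with $S$ is needed. In the second case $R'$ and all its blocks have center greater than $c$, and again no exchange is needed. This proves the claim. By Lemma~\ref{lem:group}, $\ct_Q$ maps $N_\cX=\bigoplus_{x\in\cX}N_x$ bijectively onto $\Ind_QT_\cX$.

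Let $\gamma_\cX$ be the restriction of $\gamma_x$ to the weights outside the free runs. Define the height of $\cX$ to be $\|\gamma_\cX\|$ plus the number of its special cuts. Suppose that $\ct_Q(N_{x'})\ne0$ for some $x'\in\cX'$. By Lemma~\ref{lem:exponents}, every special cut of $\cX$ is a cut of $x'$. Summing the same lemma over the parts of $x'$ outside the free runs gives $\|\gamma_\cX\|^2\le\langle\gamma_\cX,\gamma_{\cX'}\rangle$, as in \eqref{eq:height}. So either $\cX'=\cX$, or $\cX'$ has greater height. Order the classes by increasing height. The partial sums of the $N_\cX$ are then joint kernels of constant term maps, and they form the required filtration.
\end{proof}

\subsection{The excess of a cluster}
For a large atom $A$ of size $m$, put
\[
f(A)=\Big\lfloor\frac{m^2}4\Big\rfloor+\frac{\lambda(A)}2-2m-\frac12\Big\lceil\frac m2\Big\rceil-\begin{cases}\frac32&\text{if $A$ is special,}\\0&\text{otherwise.}\end{cases}
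\]
The twists of $\Delta$ have $f=\frac32$. For the other atoms of sizes $2,3,\ldots,8$, the bounds \eqref{eq:CL} show that $f$ is at least $3,\,5,\,\frac72,\,4,\,3,\,\frac92,\,\frac92$, respectively. For larger sizes they give $f>5$. We also have $f\ge m^2/4-4m+\lambda/2$. Together these show that
\begin{equation}\label{eq:f}
f(A)\ge m_A^2/4-4m_A\qquad\text{and}\qquad f(A)\ge(m_A^2+\lambda(A))/C .
\end{equation}
For a cluster, define the integer
\[
\kappa=\sum_{A\text{ large}}\big(\lfloor m_A^2/4\rfloor-2m_A\big)+\sum_{\{A,B\}}\iota(A,B)-\sum_{R\text{ free}}(1+2j_R).
\]
The middle sum runs over all unordered pairs of distinct atoms. Let $R_0$ be the run that is not free, if there is one, and let it be empty otherwise.

\begin{lemma}\label{lem:kappa}
We have $\kappa\ge\sum_Af(A)+\frac12\nu(R_0)|R_0|$. For general linear groups, $\kappa\ge5$.
\end{lemma}

\begin{proof}
Bound $\iota(A,B)$ below by the average of $\nu_A(B)$ and $\nu_B(A)$ when both atoms are large. This gives
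\[
\sum\iota(A,B)\ge\tfrac12\sum_A\lambda(A)+\tfrac12\sum_R\nu(R)|R| .
\]
Every run in a cluster has $\nu(R)\ge1$ and $|R|\ge j_R+1$. So $\frac12\nu(R)|R|-1-2j_R$ is at least $-\frac32j_R$ if $\nu(R)\ge2$, and at least $-\frac32j_R-\frac12$ if $\nu(R)=1$. The sum of the $j_R$ is at most the number of special atoms.

As $y$ crosses a weight of a large atom, $\nu(y)$ changes by $\pm1$, except at the middle weight of an atom of odd size. Exactly half of these changes end at an odd value. So at most $\sum_A\lceil m_A/2\rceil$ runs have $\nu=1$. This proves the first inequality.

Since $\kappa$ is an integer, the second inequality follows whenever $\sum f(A)\ge\frac92$. Two cases remain. If the large atoms are two twists of $\Delta$, then $\sum\iota\ge18$ and there are at most three runs, so $\kappa\ge9$. If there is only one large atom, then $\sum\iota=\lambda$ and there are at most $m-1$ runs. This gives $\kappa\ge6$ for $m=2$. For $m\ge3$ we have $\lambda\ge23-m$, and so $\kappa\ge\lfloor m^2/4\rfloor-4m+22\ge6$.
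\end{proof}

\begin{proposition}\label{prop:Z}
\leavevmode
\begin{enumerate}
\item The coefficient of $t^j$ in $Z^\pm$ is zero for $j\le5$. For $j\ge6$ it is a polynomial in $s$, whose value at $s=1$ is at most $(Cj)^j$.
\item The coefficient of $t^j$ in $Z_0$ is zero for $j<-C$. It converges for $|s|<1$, and its value at $s=1/\rho$ is at most $(CJ)^J$, where $J=|j|+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We count the classes of excess $j$ on the subquotients in Proposition~\ref{prop:cancel}.

(1) Two atoms in different parts of $Q_\cX$ contribute at least $\iota(A,B)$ to $\inv(Q_\cX)$. Two atoms in the same block interlace, so that $\iota(A,B)\le\binom m2$. There is at least one block of large atoms. Hence \S\ref{sec:degrees}, \eqref{eq:speh}, and Lemma~\ref{lem:AE} give $j\ge\kappa+1$. By Lemma~\ref{lem:kappa}, $j\ge6$ and $\sum f(A)\le j$. By \eqref{eq:f}, the quantity $X=\sum(m_A^2+\lambda(A))$, summed over large atoms, is $O(j)$.

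An atom spans at most $m_A+\lambda(A)$ integers, so the cluster has length at most $X$. The underlying partition is determined by the minima of the large atoms and their patterns of gaps, so it can be chosen in $e^{O(j)}$ ways. For each spectrum there are $e^{O(j)}$ classes $\cX$, and each subquotient has cohomology of dimension $e^{O(j)}$. By Corollary~\ref{cor:count} and \eqref{eq:f}, the number of spectra with a given partition is at most
\[
e^{O(j)}\prod_A(m_A^2)^{m_A^2/4}\le e^{O(j)}\prod_A(m_A^2)^{f(A)}\le(Cj)^j .
\]

(2) Call a large atom \emph{straddling} if it has weights of both signs. The negative weights counted in \eqref{eq:ell} belong to straddling atoms, and all large atoms of $\psi$ are straddling. Since one $d_i$ is odd, $8q(\psi)\ge(2h+1)^2-\sum m_id_i^2$. Expand the right side in terms of the atoms of $\psi$, and use $\iota(A,B)\le m_Am_B/2$ for atoms in different blocks. This gives
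\[
2q(\psi)\ge\sum_{A\subset S_0}\frac{m_A^2-m_A}4+\sum_{\{A,B\}\subset S_0}\iota(A,B).
\]
Let $i_0\ge0$ be the total codegree of our class on the general linear blocks in $R_0$, plus the amount by which its codegree on $\sigma_\psi$ exceeds $q(\psi)$. Arguing as in (1), but on both sides of $0$ and with \eqref{eq:ell}, we obtain
\begin{equation}\label{eq:central}
2j\ \ge\ 2i_0+\kappa-2|R_0|-\sum_{A\text{ straddling}}m_A .
\end{equation}

If $R_0$ is nonempty, then $\nu(R_0)\ge2$. Otherwise the symmetry would force an atom $\{-y,y\}$, which has odd $\lambda$, contrary to \eqref{eq:CL}. Put $\lambda'(A)=\lambda(A)-\nu_A(0)|R_0|$ if $R_0$ is nonempty and $\nu(R_0)\le3$, and $\lambda'(A)=\lambda(A)$ otherwise. At most three atoms have $\lambda'\ne\lambda$. Define $f'$ like $f$, with $\lambda'$ in place of $\lambda$, and subtract $m_A$ if $A$ is straddling. Then \eqref{eq:central} and Lemma~\ref{lem:kappa} give
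\[
2j\ge2i_0+\sum_Af'(A),\qquad f'(A)\ge m_A^2/4-5m_A+\lambda'(A)/2 .
\]
So $f'(A)\ge(m_A^2+\lambda'(A))/C$, except for straddling atoms with $m_A^2+\lambda'(A)$ bounded. The number of exceptions is bounded, since all but three of them are disjoint subsets of a bounded interval. Therefore
\[
j\ge-C,\qquad i_0=O(J),\qquad \sum_A(m_A^2+\lambda'(A))=O(J),\qquad \sum_A\max\{f'(A),0\}\le2J+C .
\]

Put $a=\lfloor|R_0|/2\rfloor$. For given $a$, there are $e^{O(J)}$ underlying partitions, as one sees by contracting $R_0$. If $\lambda'(A)\ne\lambda(A)$ and $m_A\ge7$, then $0$ is not in the middle gap of $A$, and the mirror gap shows that $\lambda(A)\le2\lambda'(A)$. If $\lambda'(A)\ne\lambda(A)$ and $m_A\le6$, we use the polynomial bound in Corollary~\ref{cor:count}. By \eqref{eq:spectra}, the number of spectra is at most
\[
(a+1)^Ce^{O(J)}\prod_Am_A^{\max\{f'(A),0\}}\le(a+1)^C(CJ)^J .
\]
For each spectrum, the choices of $\cX$ and of a basis class away from $R_0$ contribute $e^{O(J)}$.

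To count the choices on $R_0$, weight them by $u^{i_0}$, where $0<u\le\frac12$. Note that $\prod_{l\ge1}(1+u^l)\le3$. So each general linear block in $R_0$ has total weight at most $3u$. By Theorem~\ref{thm:arthur}, the block of $\psi$ in $R_0$ contributes a factor of at most $3$. Summing over the subdivisions of $R_0$ gives at most $3(1+3u)^a$. Hence the coefficient of $t^j$ in $Z_0$, evaluated at $0<s<1$, is at most
\[
(CJ)^J\,u^{-CJ}\sum_{a\ge0}(a+1)^C(1+3u)^as^a .
\]
It remains to choose $u$ with $(1+3u)s<1$.
\end{proof}

\section{Classes from even unimodular lattices}\label{sec:lattices}

Let $h$ be a large multiple of $4$, and let $r\ge0$. Let $F$ be the irreducible representation of $\Or(2h)$ whose Young diagram has $h$ rows of length $r+1$. The space of level one automorphic forms with these coefficients on the definite orthogonal group is
\[
\mathcal M(h,r)=\bigoplus_LF^{\Or(L)},
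\]
where $L$ runs over the even unimodular lattices of rank $2h$.

The mass of this genus is $h^{h^2}e^{O(h^2)}$, by the Minkowski--Siegel formula. By Bannai's theorem \cite{Bannai}, the proportion of the mass coming from lattices with $\Or(L)=\{\pm1\}$ tends to $1$. Since $-1$ acts trivially on $F$, we have $\dim\mathcal M(h,r)\ge h^{h^2}e^{-O(h^2)}$.

By Arthur's multiplicity formula for definite orthogonal groups \cite{Taibi19}, the Hecke eigenspaces in $\mathcal M(h,r)$ have bounded dimension; see also \cite[\S8.5]{CL}. Each has a parameter $\{\pi_i[d_i]\}$, consisting of blocks of the kind in Theorem~\ref{thm:arthur} that partition $\pm[r+1,r+h]$. All $m_i$ are even, because $0$ is not a weight.

\begin{lemma}\label{lem:good}
There is an absolute constant $C_1$ with the following property. Put $u=C_1h/\log h$. For $0\le r\le h$, at least $h^{h^2}e^{-O(h^2)}$ of the parameters in $\mathcal M(h,r)$ have an atom of size at least $2h-u$.
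\end{lemma}

\begin{proof}
The other parameters have $\sum m_A^2\le2h(2h-u)$. There are $h^{O(h)}$ partitions of the weights, and $\sum\lambda(A)=O(h^2)$. The bound \eqref{eq:spectra} applies here too, so there are at most $h^{h^2-hu/2}e^{O(h^2)}$ such parameters. For large $C_1$ this is negligible compared with $\dim\mathcal M(h,r)$.
\end{proof}

Call the parameters in the lemma \emph{good}. They satisfy $d_i\le u$ for all $i$, and $\sum m_id_i^2\le2h+u^2$. We now turn them into holomorphic differential forms by means of theta series, a construction due to Freitag and Weissauer \cite{Weissauer}.

\begin{proposition}\label{prop:theta}
If $r\ge C_1h/\log h$ and $g=h+r$, then $H_c^i(\cA_g)$ has dimension at least $h^{h^2}e^{-O(h^2)}$ for $i=\binom{g+1}2+\binom{r+1}2$.
\end{proposition}

\begin{proof}
By \cite{KV}, theta series with pluriharmonic coefficients map $\mathcal M(h,r)$ to Siegel modular forms of genus $g$ and highest weight $(g+1,\ldots,g+1,h,\ldots,h)$, with $h$ entries $g+1$. This is the sum of the weights $e_a+e_b$ of $\operatorname{Sym}^2\CC^g$ with $a\le b$ and $a\le h$. So it is a highest weight of $\bigwedge^p\operatorname{Sym}^2\CC^g$, where $p=\binom{g+1}2-\binom{r+1}2$, and the theta series are holomorphic $p$-forms on $\cA_g$. As $p<\dim\cA_g$, such forms extend to a smooth compactification of a finite cover \cite{FP}. By Hodge theory, they inject into $H^p(\cA_g;\CC)$, which is dual to $H^i_c(\cA_g;\CC)$.

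Eigenforms with distinct parameters have theta series with distinct Hecke eigenvalues \cite{Rallis}. So we only need nonvanishing. If $g\ge2h$, the theta map is injective, as one sees from the Fourier coefficients at the Gram matrices of the lattices $L$, extended by zero. Assume that $g<2h$, and let $\Pi$ be generated by an eigenform with good parameter. Its standard $L$-function is $\prod_i\prod_jL(z+j,\pi_i)$, with $|j|\le(d_i-1)/2<r$. The Euler product converges absolutely at $z=r+1$, so it does not vanish there.

We use the results of Gan, Qiu, and Takeda \cite{GQT} on lifts from $\Or(2h)$ to $\Sp_{2g'}$, for $h\le g'<2h$; see also \cite{Yamana}. Suppose that the lifts of $\Pi$ to lower genus vanish, and that its local lifts to genus $g'$ do not. Then the inner product of two lifts is $L(g'-h+1,\Pi)$ times a product of normalized local zeta integrals, and the global lift is nonzero exactly when this $L$-value is nonzero.

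In our case the local lifts are all nonzero exactly when $g'\ge h$, by \cite{KV} and because $\Pi$ is unramified. So the first genus $g'$ with a nonzero global lift satisfies $h\le g'\le g$. The zeta integrals of unramified vectors are nonzero, so the lift to genus $g'$ is nonzero on vectors that are unramified at all primes. The $F$-isotypic part of the real Weil representation is generated by pluriharmonic polynomials times the Gaussian \cite{KV}. Hence the classical theta series of genus $g'$ is nonzero. It is the image of the theta series of genus $g$ under the Siegel operator, so that series is nonzero too.
\end{proof}

The next proof follows the principle, familiar from \cite{RS}, that classes of lowest degree cannot be killed.

\begin{proposition}\label{prop:GL}
There are $g\le2h+1$ and $k=h^2+O(h^2/\log^2h)$ with $b_0(g,k)\ge h^{h^2}e^{-O(h^2)}$.
\end{proposition}

\begin{proof}
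Take a good parameter with $r=0$, and add the point $0$. This is a datum $x$ for $\GL_n$, where $n=2h+1$. Let $\fs$ be its spectrum. Since $\gamma_x=0$, the module $I_x$ is a submodule of $\bA_\fs$. All parts have center $0$, so $\ell(Q_x)=\frac12\dim\mathfrak n$. The group $\pi_0(K\cap L_{Q_x})$ is the product of the component groups for the blocks with $m$ even, and on each of them both signs occur in the top codegree. Hence $I_x$ has nonzero cohomology in codegree
\[
i=\tfrac12\tbinom{n+1}2+\sum\theta(m,d)=h^2+O(h^2/\log^2h).
\]

The $\pi_i$ are distinct, so every datum of spectrum $\fs$ is obtained by subdividing the blocks of $x$. Subdivision does not increase $\sum\theta$. By \eqref{eq:top}, $\bA_\fs/I_x$ has no cohomology in codegree $i+1$. So the cohomology of $I_x$ in codegree $i$ injects into that of $\bA_\fs$. Distinct parameters give distinct spectra, and there are $O(h^2)$ possible values of $i$. As $n$ is odd, $P_n/\SL_n(\ZZ)=P_n/\GL_n(\ZZ)$. The proposition follows from \eqref{eq:inflation}.
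\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:fixed}, \ref{thm:above}, and~\ref{thm:SL}}

\subsection{Upper bounds}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:SL}]
We bound the coefficient of $s^gt^k$ in the series of Proposition~\ref{prop:product}. The series $Y^\pm$ have no negative powers of $t$, and the exponents of $t$ in the numerators are bounded below. So we may discard the terms of $Z^\pm$ and $Z_0$ with exponent greater than $k+C$. Put
\[
\varepsilon=\min\{1,(k+1)/g\},\qquad s=e^{-\varepsilon}/\rho,\qquad t=\eta\min\{1/(k+1),\,\varepsilon^{1/5}\},
\]
where $\eta>0$ is a small absolute constant.

Since $\sum_{j\ge1}\rho^{-2j-1}=1$, we have $V^-\le V^+\le e^{-3\varepsilon+2t^5}\le e^{-2\varepsilon}$. By Proposition~\ref{prop:Z},
\[
(1+\xi^\pm)Z^\pm\le2\sum_{j=6}^{k+C}(Cj)^jt^{j-1}\le2t^5\sum_{j\ge6}C^jj^6\big((k+C)t\big)^{j-6}=O(\eta^5\varepsilon).
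\]
So $1-Y^\pm\ge\varepsilon/C$ when $\eta$ is small. Likewise $\Lambda=O(1)$ and $Z_0=O(t^{-C})$. All coefficients are nonnegative, so the coefficient of $s^gt^k$ is
\[
O\big(s^{-g}t^{-k-C}\varepsilon^{-1}\big)=\rho^g\max\big\{(k+1)^k,\ (g/(k+1))^{k/5}\big\}\,e^{O(k+\log g)}.
\]
This is the required bound.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:above}]
Suppose that $I_x$ has cohomology in excess $k$. In the sums below, $(m,d)$ runs over all blocks of $x$, so that $\sum md=2g+1$. By \eqref{eq:top}, $z\le\frac12(\sum md^2)^{1/2}+O(g^{1/2})$.

The blocks with $d\le m$ contribute $O(g^{3/2})$ to $\sum md^2$, and those with $d>m$ contribute $O(g^{3/2})$ to $\sum dm^2$. Hence
\[
\Big(\sum dm^2\Big)^{1/2}+\Big(\sum md^2\Big)^{1/2}\le\sum_{d\le m}md+\sum_{d>m}md+O(g^{3/4})=2g+O(g^{3/4}).
\]
It follows that $\frac14\sum_Am_A^2=\frac14\sum dm^2\le(g-z)^2+O(g^{7/4})$.

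There are $g^{O(g)}$ ways to partition $\Sigma$ into atoms and parts, and $\sum\lambda(A)=O(g^2)$. By \eqref{eq:spectra}, the number of such data is at most $g^{(g-z)^2}e^{O(g^2)}$. Each contributes a space of dimension $e^{O(g)}$.
\end{proof}

\subsection{Lower bounds}
Let $w(a,j)$ be the coefficient of $s^at^j$ in $1/(1-V^+)$. It counts the words of genus $a$ and excess $j$ in an alphabet of canonical classes. The series $1/(1-Y^+)$ counts words in a larger alphabet, whose letters all have positive genus. So Proposition~\ref{prop:product} and concatenation of words give
\begin{equation}\label{eq:concat}
b(g+a,k+j)\ge w(a,j)\,b(g,k),\qquad b_0(g+a,k+j)\ge w(a,j)\,b_0(g,k).
\end{equation}

We need two estimates for $w$. The numbers $w(a,0)$ have generating series $(1-s^2)/(1-s^2-s^3)$, so $w(a,0)\ge\rho^a/C$ for $a\ge5$. There is a letter of genus $5$ and excess $5$. Using it $e$ times, between words of excess $0$, gives
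\begin{equation}\label{eq:w1}
w(a,5e)\ge C^{-e-1}\rho^a\binom ae\qquad\text{for }a\ge20(e+1).
\end{equation}

Every $j\ge41$ is a sum of distinct numbers $4l+1$ with $l\ge1$ \cite[\S7.3]{BCGP}. One can take all $l=O(\sqrt j)$. Indeed, for large $j$, choose $e\equiv j\pmod 4$ with $e=\frac12\sqrt j+O(1)$. The sums of $e$ distinct integers in $[1,2\sqrt j]$ fill an interval, which contains $(j-e)/4$. So there is a letter of excess $j$ and genus $O(\sqrt j)$, and
\begin{equation}\label{eq:w2}
w(a,j)\ge\rho^{a-C\sqrt j}\qquad\text{for }j\ge41\text{ and }a\ge C\sqrt j .
\end{equation}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main}, \ref{thm:above}, and~\ref{thm:SL}]
Suppose first that $k$ is bounded. It then suffices to give a lower bound of order $\rho^g$. For $b_0$ this is \eqref{eq:w2}. For $b$ it follows from \eqref{eq:concat}, because $\Lambda$ contains every even power of $t$ and $V^+$ contains $t^5$. From now on $k$ is large.

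\emph{The binomial term.} If $k\le g^{1/6}$, apply \eqref{eq:w1} with $e=\lfloor(k-41)/5\rfloor$, and add one letter of bounded genus and excess $k-5e$. This gives
\[
b(g,k)\ge b_0(g,k)\ge\rho^g\binom g{\lfloor k/5\rfloor}e^{-O(k+\log g)}.
\]
The same argument works for $k\le g/100$. For larger $k$ the binomial coefficient is $e^{O(k)}$, and it is absorbed by the factorial terms.

\emph{The factorial term for $b$.} Let $k\le g^2$. Put $y=\min\{g,\lfloor\sqrt{2k}\rfloor\}$ and $z=\max\{2k-g^2,0\}^{1/2}$, so that $2k=y^2+z^2+O(y)$. Let $g'=y-\lceil C_1^2y/\log^2y\rceil$. Let $r$ be the largest integer congruent to $g'$ modulo $4$ such that
\[
k'=\binom{g'+1}2+\binom{r+1}2-2g'\le k-41 .
\]
Then $k-k'=O(y)$ and $r^2=z^2+(2+o(1))C_1^2y^2/\log^2y$. Hence
\[
C_1y/\log y\le r\le z+O(y/\log y).
\]

Put $h=g'-r$. If $h$ is not large, then $z=g-O(g/\log g)$, and there is nothing to prove. Otherwise Proposition~\ref{prop:theta} gives $b(g',k')\ge h^{h^2}e^{-O(h^2)}$. Since $g-g'$ is much larger than $\sqrt y$, we may apply \eqref{eq:concat} and \eqref{eq:w2}. Using $h\ge y-z-O(y/\log y)$, we obtain
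\[
\log b(g,k)\ge g\log\rho+(y-z)^2\log y-O(y^2).
\]
For $k\le g^2/2$ the right side is $g\log\rho+\log k!-O(k)$. This completes the proof of Theorem~\ref{thm:main}. For $k\ge g^2/2$ we have $y=g$, which completes the proof of Theorem~\ref{thm:above}.

\emph{The factorial term for $b_0$.} Choose a multiple $h$ of $4$ with $h=\sqrt k\,(1-C_2/\log^2k)+O(1)$, where $C_2$ is a large constant. Proposition~\ref{prop:GL} gives $g'\le2h+1$ and $k'$ with
\[
41\le k-k'=O(k/\log^2k),\qquad b_0(g',k')\ge\sqrt{k!}\,e^{-O(k)}.
\]
If the constant in the hypothesis $k\le\frac14g^2(1-C/\log g)$ is large enough, then $g-g'$ exceeds any prescribed multiple of $\sqrt k/\log k$. So \eqref{eq:concat} and \eqref{eq:w2} give $b_0(g,k)\ge\rho^g\sqrt{k!}\,e^{-O(k)}$. Finally, $H^{\binom g2-g-k}(\SL_g(\ZZ))$ is dual to $H_c^{2g+k}(P_g/\SL_g(\ZZ))$, whose dimension is at least $b_0(g,k)$ by \eqref{eq:inflation}. This proves Theorem~\ref{thm:SL}.
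\end{proof}

Corollary~\ref{cor:log} follows, because $\log g+k\log(2+g/(k+1))=o(g+\log k!)$ uniformly in $k$.

\subsection{Fixed excess}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
By Proposition~\ref{prop:Z}, the coefficient of each power of $t$ in $Y^+$, $\Lambda$, and $Z_0$ is holomorphic for $|s|<1$. The coefficient of $t^0$ in $1-Y^+$ is $(1-s^2-s^3)/(1-s^2)$, whose only zero in the unit disc is $1/\rho$. By Proposition~\ref{prop:product}, the series $\sum_gb(g,k)s^g$ and $\sum_gb_0(g,k)s^g$ are therefore meromorphic in the unit disc, with no pole except possibly at $1/\rho$. Subtracting the principal parts gives the asymptotic formulas. The constants in Theorems~\ref{thm:main} and~\ref{thm:SL} are absolute, so those theorems show that the polynomials are nonzero, of degree $k/5+O(1)$. In the remaining case, $b_0(g,0)=w(g,0)$, and the polynomial is a positive constant.
\end{proof}

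\end{document}
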